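\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\G}{\mathbf G}
\newcommand{\Gad}{\overline{\mathbf G}}
\newcommand{\g}{\mathfrak g}
\newcommand{\mo}{\mathfrak o}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ade}{\mathbb A}

\numberwithin{equation}{section}
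\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theostar}{Theorem}
\renewcommand*{\thetheostar}{\Alph{theostar}}

\title[Thin parts, uniformly in the Lie group]{Benjamini--Schramm convergence of arithmetic locally symmetric spaces, uniformly in the Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In an irreducible congruence locally symmetric space of volume $V$ and absolute rank $r$, the points of injectivity radius at most $cr^{-2}\log V$ have total volume at most $V^{1-c/r}$, where $c>0$ is an absolute constant. Both exponents have the optimal order of magnitude. We deduce that Benjamini--Schramm convergence holds without fixing the symmetric space.
\end{abstract}

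\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G=\prod_iG_i$ be a connected semisimple Lie group with trivial centre and noncompact simple factors $G_i$, and let $X$ be its symmetric space. For a lattice $\Gamma\subset G$, the $R$-thin part $M_{\le R}$ of $M=\Gamma\bs X$ is the image of the set of points moved a distance at most $2R$ by some $\gamma\in\Gamma\setminus\{1\}$. Following \cite{7S}, a sequence of such quotients Benjamini--Schramm converges to $X$ if $\vol(M_{\le R})/\vol M\to0$ for every $R$.

Fr\k{a}czyk, Hurtado and Raimbault \cite[Theorem A]{FHR} proved this for all sequences of pairwise non-conjugate irreducible congruence lattices in a fixed group $G$. Their proof gives no rate. They conjectured \cite[Conjecture 1.1]{FHR} that there are $\alpha,\beta>0$, depending on $G$, such that every congruence quotient satisfies
\begin{equation}\label{e:conj}
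\vol(M_{\le\beta\log\vol M})\le(\vol M)^{1-\alpha}.
\end{equation}

Rates are known in several cases. For congruence covers of a fixed compact manifold, \eqref{e:conj} is essentially \cite[Theorem 1.12]{7S}; see also \cite{FL}. Fr\k{a}czyk \cite{Fr} obtained a power saving, at smaller radius, for torsion-free congruence lattices in $\mathrm{PGL}_2(\RR)$ and $\mathrm{PGL}_2(\CC)$. A saving exponential in the degree of the trace field is \cite[Theorem D]{FHR0}. For all lattices in a simple group of higher rank, Gekhtman, Machado, Solan and Yifrach \cite{GMSY} give the rate $(\log^*\vol M)^{-1/8}$. In each of these results $G$ is fixed.

We prove \eqref{e:conj} in a form which is uniform in $G$, with exponents of the right order. To compare different groups we need two normalisations. As in \cite{FHR}, volumes come from the Haar measure for which the compact form of $G$ has volume one. Unless we say otherwise, thin parts are taken for the invariant metric
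\[
d_F(o,go)=\sum_i\log\|\Ad g_i\|,
\]
where the operator norms come from the Cartan involution at the base point $o$. Let $d_X$ be the Riemannian metric for which each factor of $X$ has minimal sectional curvature $-1$. If $G$ has $b$ simple factors then $d_F\le\sqrt b\,d_X$. Thus for simple $G$ our thin parts contain the Riemannian ones, and in real rank one they are the same.

Let $r$ be the absolute rank of the simple factors of $G$, so that $r=n-1$ for both $\mathrm{PSL}_n(\RR)$ and $\mathrm{PSL}_n(\CC)$. If $\Gamma$ is an irreducible arithmetic lattice whose trace field has degree $d$, we put
\[
L(M)=d\log(2r)+r^{-2}\log^+\vol M.
\]

\begin{theostar}\label{t:main}
There is an absolute constant $c>0$ such that, for every $G$ and every irreducible congruence arithmetic lattice $\Gamma\subset G$, the orbifold $M=\Gamma\bs X$ satisfies
\[
\vol\left(M_{\le cL(M)}\right)\le e^{-crL(M)}\vol M.
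\]
In particular \eqref{e:conj} holds with $\alpha=c/r$ and $\beta=c/r^2$.
\end{theostar}

The lattice may have torsion and need not be uniform. Since $c$ is absolute, we can remove from \cite[Theorem A]{FHR} the hypothesis that the Lie group is fixed.

\begin{theostar}\label{t:BS}
Let $M_n=\Gamma_n\bs X_n$ be irreducible arithmetic orbifolds with the Riemannian metrics $d_{X_n}$. Assume that they are congruence and pairwise non-isometric, or that $\dim X_n\to\infty$. Then $\vol((M_n)_{\le R})/\vol M_n\to0$ for every $R>0$.
\end{theostar}

The dependence on $G$ in Theorem \ref{t:main} cannot be improved beyond the value of $c$.

\begin{theostar}\label{t:sharp}
Let $G$ be simple with $r\ge9$.
\begin{enumerate}
\item If \eqref{e:conj} holds with $\alpha,\beta>0$ for all congruence lattices of large enough covolume in $G$, then $\alpha\le2/r$ and $\beta\le2/r^2$.
\item If $G$ is split or complex, then $M=M_{\le CL(M)}$ for every arithmetic quotient $M$, where $C$ is absolute.
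\end{enumerate}
\end{theostar}

So for split or complex simple groups of large rank, the injectivity radius at a typical point of any congruence quotient is $L(M)$ up to an absolute factor.

\subsection{Outline of the proof of Theorem \ref{t:main}}

The proof in \cite{FHR} rests on the Zariski density of invariant random subgroups \cite{7S}. We first prove a quantitative substitute: if the thin part is not very small, then at half of the points of the adelic quotient the rational elements of small height span $\End(\g)$. The use of property $(\tau)$ to make such statements effective is inspired by \cite{EMV,EMMV}. We apply it to orthogonal projections, as in the dimension expanders of Lubotzky and Zelmanov \cite{LZ}, after passing to the radial isotropic position of Tyler and Forster \cite{Ty,Fo}.

We then show that this spanning property bounds each factor in the covolume: the rank, the discriminant, the parahoric factors and the level. The rank is bounded by a lattice point count, based on the proof of the reverse Minkowski theorem by Regev and Stephens-Davidowitz \cite{RS}. The discriminant is bounded by a Fourier argument, and the parahoric factors by a Gram determinant. The level is bounded by counting fixed points, as in \cite{7S,FL}. Here uniformity comes from a modified congruence filtration and from the character bounds of Larsen and Tiep \cite{LT}. When the covolume is at most exponential in $d$ we use Breuillard's height gap theorem \cite{Br}, following \cite{FHR0}.

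\subsection{Further questions}

We do not determine the best exponents for an individual group, and we have not computed $c$.

\begin{question}
Let $\alpha(G)$ be the supremum of the $\alpha$ for which \eqref{e:conj} holds, for some $\beta>0$, for all congruence lattices of large covolume. Does $r\alpha(G)$ converge along $G=\mathrm{PSL}_{r+1}(\RR)$, and to what limit?
\end{question}

\subsection{Outline of the paper}

Section \ref{s:prelim} contains preliminaries and Section \ref{s:span} establishes the spanning property. In Section \ref{s:proof} we prove Theorems \ref{t:main} and \ref{t:BS}, assuming four estimates which are proved in Sections \ref{s:rank}--\ref{s:level}. Section \ref{s:sharp} proves Theorem \ref{t:sharp}.

\section{Algebraic groups and arithmetic lattices}\label{s:prelim}

Throughout, $c$, $C$ and the constants implied by $\ll$ are positive and absolute unless stated otherwise. They may change from line to line. We fix a large absolute constant $r_0$, and speak of \emph{large rank} if $r\ge r_0$ and of \emph{bounded rank} otherwise.

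\subsection{Congruence lattices}

Let $k$ be the trace field of $\Gamma$ and $\Delta_k$ the absolute value of its discriminant. At a finite place $w$ we have the ring of integers $\mo_w$, a uniformiser $\varpi$, and the residue field $\FF_w$ of order $q_w$. We normalise $|\varpi|_w=q_w^{-1}$.

There is an absolutely almost simple, simply connected $k$-group $\G$, with adjoint group $\Gad$, such that $G$ is the product of the noncompact groups $\Gad(k_w)^\circ$, $w\mid\infty$, and $\Gamma$ is an arithmetic subgroup of $\Gad(k)$ \cite[Proposition 1.2]{BP}. Let $\g$ be the Lie algebra and $N=\dim\G$. Then $r^2\le N\le4r^2$.

Let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\G(k)$, and $U$ its closure in $\G(\Ade_f)$. By strong approximation $U$ is compact and open. We call $\Gamma$ \emph{congruence} if $\tilde\Gamma=\G(k)\cap U$. This includes the congruence lattices of \cite{FHR}, and all maximal arithmetic lattices \cite[Proposition 1.4]{BP}.

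Let $\bar U$ be the closure of $\Gamma$ in $\Gad(\Ade_f)$, a compact group. We always regard the commutator as a morphism $\Gad\times\Gad\to\G$. It maps $\bar U\times\bar U$ into $U$. Finally let $Y=\G(k)\bs\G(\Ade)$, with invariant probability measure $\mu$. The natural map $Y\to M$ sends $\mu$ to the normalised volume.

\subsection{Parahoric subgroups and the volume formula}

We refer to \cite{Ti} for Bruhat--Tits theory. For each finite $w$ choose a maximal parahoric subgroup $K_w=\mathcal G_w(\mo_w)$ containing the projection of $U$, and let $K=\prod K_w$. The scheme $\mathcal G_w$ is smooth with connected fibres. Write $\fL_w$ for its Lie algebra, $K_w(j)$ for the kernel of reduction modulo $\varpi^j$, and $\mathsf M_w$ for the reductive quotient of its special fibre. A connected group of dimension $e$ over $\FF_w$ has at most $q_w^{2e}$ points, so $[K_w:K_w(1)]\le q_w^{2N}$.

Let $n_w$ be the largest dimension of an almost simple factor of $\mathsf M_w$ over $\overline{\FF}_w$, or $0$ if there is none. Put $u_w=N-n_w$. Thus $u_w=0$ exactly when $K_w$ is hyperspecial.

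Call $w$ a \emph{division place} if $\G(k_w)=\SL_m(D)$ for a noncommutative division algebra $D$. Then
\begin{equation}\label{e:uw}
u_w\ge N/2\ \text{ at division places},\qquad n_w\gg N\ \text{ at all other places}.
\end{equation}
In the first case the simple factors are of type $A_{m-1}$, with $m\le(r+1)/2$. In the second case $\G$ is isotropic, so $n_w>0$. In large rank, the diagram of $\mathsf M_w$ is then obtained by removing a Frobenius orbit of at most four vertices from a classical affine diagram with at least $r/2$ vertices. One component therefore has $\gg r$ vertices.

We define the \emph{complexity} of $\Gamma$ by
\[
\Lambda=d\log(2r)+\log\Delta_k+\frac1N\sum_wu_w\log q_w+\frac1N\log[K:U].
\]

\begin{proposition}\label{p:volume}
We have $L(M)\ll\Lambda$.
\end{proposition}

\begin{proof}
The centre of $\G$ has order at most $r+1$. Prasad's formula \cite[Theorem 3.7]{Pr}, with Tamagawa number one, therefore gives
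\[
\vol M\le(r+1)^d[K:U]\,\Delta_k^{N/2}N_{k/\QQ}(\Delta_{\ell/k})^{\mathfrak s/2}\Big(\prod_{i=1}^rm_i!\Big)^d\prod_wq_w^{u_w/2}\frac{q_w^{\dim\mathsf M_w}}{|\mathsf M_w(\FF_w)|}.
\]
Here the $m_i\le4r$ are the exponents of $\G$. The extension $\ell/k$, of degree at most $3$, and the integer $\mathfrak s\le N$ are attached to the quasi-split inner form.

The last fraction is at most $(1-q_w^{-2})^{-r}$ if $u_w=0$. It is always at most $(1-q_w^{-1})^{-r}\le\exp(1+r^2q_w^{-2})$. Since $\sum_wq_w^{-2}\le d$, these fractions contribute at most $e^{CN\Lambda}$.

The standard bound for the different gives $N_{k/\QQ}(\Delta_{\ell/k})\le6^{3d}\prod q_w^2$, the product being over the places ramified in $\ell$. It remains to see that $\mathfrak s\ll u_w$ at these places. In bounded rank this holds because $u_w\ge1$. In type ${}^2A_r$ the group $\mathsf M_w$ has rank at most $(r+1)/2$, so $u_w\gg N$. In type ${}^2D_r$ it has rank $r-1$, so $u_w\ge2r-1=\mathfrak s$ for large $r$.
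\end{proof}

\subsection{Sizes and the standard algebra}\label{ss:standard}

For $w\mid\infty$ put $\lambda_w=[k_w:\RR]$ and $|g|_w=\lambda_w\log\|\Ad g\|$.

A finite place $v$ is \emph{good} if it is not a division place and $v\nmid2$. For good $v$ put $\lambda_v=\log q_v$. Give the building at $v$ the invariant metric which on an apartment is $\operatorname{dist}(y,y')=\max_a|a(y-y')|$, where $a$ runs over the relative roots. Alcoves have diameter at most $1$. For a base point $o$, chosen in Lemma \ref{l:gap}, put $|g|_v=\lambda_v\operatorname{dist}(o,go)$. Over a splitting field, $o$ defines an ultrametric norm on the Lie algebra for which
\begin{equation}\label{e:advnorm}
\|\Ad g\|\le e^{|g|_v}.
\end{equation}
All these functions are subadditive and invariant under inversion. We write $U^v,K^v$ for the projections of $U,K$ away from $v$.

In large rank $\G$ is classical. Its standard representation has dimension $n$, with $r<n\le2r+1$, and gives a simple $k$-algebra $A$ with a morphism $\G\to\mathrm{GL}_1(A)$ whose kernel has order at most $2$. We have $A\otimes\bar k=M_n$, except in type ${}^2A_r$, where $A\otimes\bar k=M_n\times M_n$ carries the standard representation and its dual. Let $\tr\colon A\to k$ be the reduced trace.

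At $w\mid\infty$, the compact form defined by the Cartan involution gives a Hilbert--Schmidt norm and an operator norm $\|\cdot\|_w$ on $A\otimes\CC$. The standard weights lie in the convex hull of the roots, so $\|g\|_w\le\|\Ad g\|$.

At a good place $v$, either $\G(k_v)=\SL_n(k_v)$, or $A\otimes k_v=\End_D(V)$ for a hermitian or skew-hermitian space $V$ over a division algebra with $[D:k_v]\le4$. In the first case let $m=n$, and let $V$ be $k_v^n$, plus its dual if $\G$ is an outer form. In the second case let $m$ be the Witt index of $V$. Give $V$ the supremum norm in a Witt basis, completed by an orthogonal basis of the anisotropic kernel whose lengths have valuation in $[0,2)$. In both cases we regard $V$ as a $k_v$-space with a lattice $V_{\mo}$, and we have the following.
\begin{itemize}
\item We have $m\gg n$ and $\SL_m(k_v)\subset\G(k_v)$. Under $\SL_m$, the lattice $V_{\mo}$ is a direct sum of at most $8$ copies of $\mo_v^m$ or its dual, and of a trivial module of rank at most $16$.
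\item The stabiliser $\mathcal O_v$ of $V_{\mo}$ in $A\otimes k_v$ is, as a left module over itself, a sum of copies of $V_{\mo}$.
\item Let $o$ be a point of the apartment of this basis fixed by $\SL_m(\mo_v)$. Then the operator norm on $V$ satisfies $\log\|g\|_v\ll|g|_v+\lambda_v$.
\end{itemize}
The last point follows from the description of the building as a space of norms \cite{BT}.

\subsection{Spectral gap}

For a probability measure $\nu$ on $\G(k_v)$, let $\|\nu\|$ be its operator norm on $L^2_0(Y)$, the orthogonal complement of the constants. We use two known results.

The first is the uniform form of property $(\tau)$; see \cite{Cl}, \cite[\S6]{EMV} and \cite[\S4]{EMMV}. If $\G$ is isotropic at $v$, then $L^2_0(Y)^{\otimes2e}$ is a tempered representation of $\G(k_v)$ for some $e$ depending only on $r$.

The second says that if a unitary representation of $\SL_m(k_v)$, $m\ge3$, has no invariant vectors, then its restriction to each root subgroup $\SL_2(k_v)$ is tempered \cite{Oh}.

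\begin{lemma}\label{l:gap}
Let $v$ be good. We can choose $o$, and in large rank the data of \S\ref{ss:standard}, so that $|g_v|_v\le2\lambda_v$ for all $g\in\bar U$ and the following holds. For every $\tau\ge\lambda_v$ there is a probability measure $\nu$ on $\{g\in\G(k_v):|g|_v\le C\tau\}$ with $\|\nu\|\le e^{-r\tau}$. Such measures also exist at a noncompact archimedean place, with $C$ depending on $r$.
\end{lemma}

\begin{proof}
Let $q=q_v$, and let $\nu_0$ be the uniform measure on the $\SL_2(\mo_v)$-double coset of $\operatorname{diag}(\varpi,\varpi^{-1})$. Its norm in the regular representation is $(3q-1)/(q^2+q)\le q^{-1/4}$.

In large rank, $L^2_0(Y)$ has no $\SL_m(k_v)$-invariant vector, by strong approximation and the Howe--Moore theorem. Take the product of copies of $\nu_0$ in $\lfloor m/2\rfloor$ commuting root subgroups. It has norm at most $q^{-cr}$ and is supported on $|g|_v\le2\lambda_v$.

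In bounded rank take a morphism $\SL_2\to\G$ attached to a non-multipliable relative root, and a point $o$ of the apartment fixed by $\SL_2(\mo_v)$. The image of $\nu_0$ is supported on $|g|_v\ll\lambda_v$. For real unit vectors $f,f'\in L_0^2(Y)$, Jensen's inequality gives, as in \cite{Ne},
\[
\langle\nu_0f,f'\rangle^{2e}\le\int\langle gf,f'\rangle^{2e}d\nu_0(g)\le q^{-1/4}.
\]
The archimedean case is the same, with a double coset of $\mathrm{SO}(2)$ in $\SL_2(\RR)$.

In each case a convolution power gives $\nu$. Finally, at a finite place $\bar U$ fixes a point of the building. After conjugating our choices by $\G(k_v)$, this point lies in a closed alcove containing $o$.
\end{proof}

\section{Spanning by elements of small height}\label{s:span}

For $x\in Y$ put $\G_x=x^{-1}\G(k)x\subset\G(\Ade)$, and define $\Gad_x$ and $A_x$ in the same way. When we choose elements of these sets as functions of $x$, the choice is among countably many rational elements, so it can be made measurably.

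\subsection{The spanning lemma}

Fix a place $v$ and an embedding $k\to\CC$ which defines a place $w\ne v$. Let $\mathcal R$ be a finite set of pairwise non-isomorphic irreducible representations of $\G(\CC)$. Put $\mathcal A_{\mathcal R}=\prod_{\psi\in\mathcal R}\End(\psi)$ and $D_{\mathcal R}=\sum_\psi(\dim\psi)^4$. Let $l_{\mathcal R}$ be the length of $\mathcal A_{\mathcal R}$ as a $\G(\CC)$-module under conjugation.

\begin{lemma}\label{l:span}
Let $\mathcal D\subset\Gad(\Ade)$ be a Borel set, and suppose that the set $E$ of $x\in Y$ with $\Gad_x\cap\mathcal D\not\subset\{1\}$ has positive measure. Let $\nu$ be a probability measure on $\G(k_v)$ with $\|\nu\|\le\mu(E)/2D_{\mathcal R}$. Then, for $x$ in a set of measure at least $1/2$, the algebra $\mathcal A_{\mathcal R}$ is spanned by products of at most $l_{\mathcal R}$ commutators of elements of
\[
\Gad_x\cap\bigcup_{g\in\supp\nu}g\mathcal Dg^{-1}.
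\]
\end{lemma}

\begin{proof}
Put $\Phi(g)=(\psi(g)\otimes\psi(g)^{-1})_{\psi\in\mathcal R}\in\CC^{D_{\mathcal R}}\setminus\{0\}$. This is well defined on $\Gad(\CC)$, and the image of $[g,g']$ in $\mathcal A_{\mathcal R}$ is a bilinear function of $\Phi(g)$ and $\Phi(g')$. For $x\in E$ choose $\gamma(x)\ne1$ in $\Gad_x\cap\mathcal D$. Let $F(x)=\Phi(\gamma(x)_w)$ and $\omega=F_*(\mu|_E)$.

Among the nonzero subspaces maximising $\omega(W)/\dim W$, choose $W$ of least dimension, and call this ratio $a$. Then $a\ge\mu(E)/D_{\mathcal R}$, and $\omega(W')<a\dim W'$ for $0\ne W'\subsetneq W$. By these strict inequalities the convex function $g\mapsto\int_W\log(|gz|/|z|)\,d\omega(z)$ on $\mathrm{SU}(W)\bs\SL(W)$ has positive slope at infinity in every direction, so it has a minimum. At the minimum we obtain a hermitian structure on $W$ for which
\[
\int_WP_z\,d\omega(z)=a\cdot\mathrm{Id},
\]
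where $P_z$ is the orthogonal projection onto $\CC z$. This is the position of \cite{Ty,Fo}.

Let $f(x)=P_{F(x)}$ if $x\in E$ and $F(x)\in W$, and let $f(x)=0$ otherwise. Applying the spectral gap to each matrix entry gives
\[
\int_Y\Big\|\int f(xg)\,d\nu(g)-a\cdot\mathrm{Id}\Big\|_{HS}^2d\mu(x)\le\|\nu\|^2\le a^2/4.
\]
So $\int f(xg)\,d\nu(g)$ is invertible on a set of measure at least $1/2$. For $x$ in this set, the span of the $F(xg)$ with $g\in\supp\nu$ contains $W$. Note that $F(xg)$ is the value of $\Phi$ at the $w$-component of $g\gamma(xg)g^{-1}\in\Gad_x$.

Since $\omega(W)>0$, there is $\gamma_0\in\Gad(k)\setminus\{1\}$ such that $\Phi(y^{-1}\gamma_0y)\in W$ for a set of $y\in\G(k_w)$ of positive measure. Such a set is Zariski dense. Hence $W\supset\Phi(\mathcal C)$, where $\mathcal C$ is the complex conjugacy class of $\gamma_0$.

By bilinearity, the span of our commutators contains the span $W_1\subset\mathcal A_{\mathcal R}$ of $[\mathcal C,\mathcal C]$. The set $[\mathcal C,\mathcal C]$ is invariant under conjugation, contains $1$ and generates $\G(\CC)$. So the submodules $W_1\subset W_1^2\subset\cdots$ increase strictly until they reach $\mathcal A_{\mathcal R}$. This takes at most $l_{\mathcal R}$ steps.
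\end{proof}

If $x\in Y$ lies above $M_{\le\tau/4}$, then $\Gad_x$ contains a nontrivial element of
\[
\mathcal D_\tau=\Big\{g\in\Gad(\Ade):g_f\in\bar U,\ \sum_{w\mid\infty}|g_w|_w\le\tau\Big\}.
\]

\subsection{Spanning boxes}

\begin{definition}
Let $v$ be good, and let $\Sigma$ consist of $v$ and the archimedean places. A \emph{box} at $v$ is a set
\[
\mathcal B=\prod_{w\in\Sigma}\{g\in\G(k_w):|g|_w\le h_w\}\times U^v,\qquad h_w\ge\lambda_w.
\]
Its \emph{height} is $h=\sum h_w\ge d+\lambda_v$. Put $S_x=\G_x\cap\mathcal B$. Let $Y_0$ be the set of $x\in Y$ such that $xS_xx^{-1}$ spans $\End(\g)$ over $k$ and, in large rank, also spans $A$. The box is \emph{spanning} if $\mu(Y_0)\ge1/2$.
\end{definition}

For $w\mid\infty$ we write $T_w=e^{h_w/\lambda_w}\ge e$. We write $T_\iota=T_w$ if the embedding $\iota\colon k\to\CC$ defines $w$. Thus $\prod_\iota T_\iota\le e^h$.

\begin{proposition}\label{p:box}
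Let $v$ be good and $\tau\ge d+\lambda_v$. If $\vol(M_{\le\tau/4})\ge e^{-r\tau}\vol M$, then there is a spanning box at $v$ of height $h\ll\tau$.
\end{proposition}

\begin{proof}
Cover $\mathcal D_\tau$ by the sets on which $g_f\in\bar U$ and $|g_w|_w\le a_w$ for all $w\mid\infty$, where the $a_w$ are positive integers with sum at most $\tau+d$. There are at most $2^{\tau+d}\le4^\tau$ of them. For one of them, say $\mathcal D$, we have $\mu(E)\ge4^{-\tau}e^{-r\tau}$.

Let $\mathcal R$ consist of the adjoint representation and, in large rank, of the representations occurring in $A$. The tensor squares of these have boundedly many constituents, so $l_{\mathcal R}\ll1$. Also $D_{\mathcal R}\le3N^4$. Lemma \ref{l:gap} gives a measure $\nu$ supported on $|g|_v\ll\tau$ to which Lemma \ref{l:span} applies. The resulting products of commutators lie in the box with $h_w=Ca_w$ and $h_v=C\tau$.
\end{proof}

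\subsection{The case of large degree}

For fixed $G$ the next statement is contained in \cite[Theorem D]{FHR0}, up to the constants. We need it uniformly in the number of simple factors.

\begin{proposition}\label{p:degree}
For each $r$ there is $c_r>0$ such that $\vol(M_{\le\tau/4})\le e^{-r\tau}\vol M$ whenever $2\le\tau\le c_rd$.
\end{proposition}

\begin{proof}
In this proof constants depend on $r$. We take $c_r\le1/2$, so that $k$ has at least two archimedean places. By Jordan's theorem, the irreducible representations of finite subgroups of $\mathrm{GL}_N(\CC)$ have bounded dimension. Let $\mathcal R$ consist of the adjoint representation and of another irreducible representation of $\Gad$ whose dimension exceeds this bound.

Suppose the inequality fails. Apply Lemma \ref{l:span} to $\mathcal D_\tau$, with $v$ a noncompact archimedean place. Extracting a basis, we find $x$ and a set $S\subset\G_x$ of bounded size which spans $\mathcal A_{\mathcal R}$. Its finite components lie in $U$, and $\sum_{w\mid\infty}\max_{g\in S}|g_w|_w\ll\tau$.

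The group generated by $\Ad S$ is irreducible on $\g\otimes\CC$, so it is finite or Zariski dense in $\Gad$. By the choice of $\mathcal R$ it is not finite. Breuillard's theorem \cite{Br} says that, for a finite subset of $\mathrm{GL}_N(k)$ generating a group which is not virtually solvable, the sum over all places of $\log^+$ of its joint spectral radius, weighted by local degrees, is at least $\eps(N)d$. Hence $d\ll\tau$, which is false if $c_r$ is small.
\end{proof}

\section{The volume of the thin part}\label{s:proof}

We prove Theorems \ref{t:main} and \ref{t:BS} assuming the following result, whose proof takes up the next three sections.

\begin{theorem}\label{t:estimates}
If there is a spanning box of height $h$ at a good place $v$, then
\begin{gather}
d\log(2r)\ll h,\label{e:rank}\\
\sum_wu_w\log q_w\ll Nh,\label{e:para}\\
\log\Delta_k\ll h,\label{e:disc}\\
\log[K^v:U^v]\ll Nh.\label{e:level}
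\end{gather}
\end{theorem}

The last estimate says nothing about the level at $v$, so we use two places.

\begin{lemma}\label{l:places}
There are good places $v,v'$ with $\lambda_v,\lambda_{v'}\le d\log(C\Lambda/d)$ and
\[
[K:U]\le[K^v:U^v]\,[K^{v'}:U^{v'}]\,(q_vq_{v'})^{2N}.
\]
\end{lemma}

\begin{proof}
For every prime $p$ we have $d\log p\le\sum_{w\mid p}\log q_w+\ord_p(\Delta_k)\log p$. By \eqref{e:uw}, the primes having only division places above them satisfy $d\sum\log p\le2\Lambda$. Chebyshev's estimate then gives two distinct odd primes $p,p'\le C\Lambda/d$ with good places $v\mid p$ and $v'\mid p'$.

We have $[K:U]=[K^v:U^v][K_v:U\cap K_v]$. The projection of $U\cap(K_v\times K_{v'})$ to $K_v$ has index at most $[K^{v'}:U^{v'}]$. The subgroup $U\cap(K_v(1)\times K_{v'}(1))$ has index at most $(q_vq_{v'})^{2N}$ in $U\cap(K_v\times K_{v'})$. It is closed in the product of a pro-$p$ group and a pro-$p'$ group, for the two primes $p\ne p'$, so it is the product of its projections. Its projection to $K_v$ therefore lies in $U\cap K_v$.
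\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Let $\eps>0$ be small. Choose $C_1$, depending on $\eps$, so that $\Lambda\ge C_1d$ implies $d+d\log(C\Lambda/d)\le\eps\Lambda$.

Suppose first that $\Lambda\ge C_1d$, and put $\tau=\eps\Lambda$. We claim that
\begin{equation}\label{e:goal}
\vol(M_{\le\tau/4})\le e^{-r\tau}\vol M.
\end{equation}
Otherwise Proposition \ref{p:box} gives spanning boxes of height $\ll\tau$ at both places of Lemma \ref{l:places}. Theorem \ref{t:estimates} then bounds each of the four terms of $\Lambda$, and gives $\Lambda\le C\eps\Lambda$ with $C$ independent of $\eps$. We fix $\eps$ so that this is impossible.

Suppose next that $\Lambda<C_1d$. Then $r\le e^{C_1}$. Proposition \ref{p:degree} gives \eqref{e:goal} with $\tau=c\Lambda$, unless $\Lambda\ll1$.

By Proposition \ref{p:volume}, the theorem is now proved outside a family on which $L(M)$ is bounded. In this family $r$, $d$ and $\vol M$ are bounded. There are then finitely many groups $G$, and finitely many lattices up to conjugacy by the theorems of Wang and Borel \cite{Wa,Bo}. For each of them $\vol(M_{\le R})\to0$ as $R\to0$, so it suffices to decrease $c$. \qed

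\subsection{Proof of Theorem \ref{t:BS}}

The number of simple factors of $G$ is at most $d\le2L(M)$. So the Riemannian $R$-thin part lies in $M_{\le R\sqrt{2L(M)}}$, and for congruence lattices it suffices to have $L(M_n)\to\infty$. In the first case this is the finiteness statement just used. In the second case we replace $\Gamma_n$ by a maximal lattice containing it. This is congruence, and the relative volume of the thin part does not decrease. Since $\dim X\le4dr^2$, we have $d\log(2r)\to\infty$. \qed

\section{Estimate for the rank}\label{s:rank}

We prove \eqref{e:rank}. Since $h\ge d$, we may assume that the rank is large. We compare an upper and a lower bound for the number of small elements of $A_x$.

For $w\notin\Sigma$ let $\mathcal O_w$ be the order spanned by $K_w$ in $A\otimes k_w$. Call $y\in A_x$ \emph{$j$-small} if
\[
y_w\in\mathcal O_w\ \ (w\notin\Sigma),\qquad\|y\|_w\le T_w^j\ \ (w\mid\infty),\qquad\|y\|_v\le e^{jh}.
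\]
We say \emph{small} when $j$ is an absolute constant. The elements of $S_x$ are small, and so are sums and products of boundedly many small elements.

We write $\rk y$ for the rank of $y_v$ on the $k_v$-space $V$. It is at least the rank of $y$ in $A\otimes\bar k$. Let $\cN(s,\eta)$ be the set of matrices over $k_v$ which are the sum of a matrix of rank at most $s$ and a matrix of norm at most $\eta$.

\subsection{Slopes}

We use the slopes of hermitian vector bundles over $\operatorname{Spec}\mo_k$ \cite[Appendix A]{Bost}, without dividing degrees by $d$. The height $\operatorname{ht}\phi$ of a $k$-linear map between such bundles is the sum of the logarithms of its operator norms, over all finite places and all complex embeddings. The slope inequality says that $\hat\mu_{\min}(\mathcal F)\le\hat\mu_{\max}(\mathcal F')+\operatorname{ht}\phi$ for every nonzero $\phi$ from $\mathcal F\otimes k$ to $\mathcal F'\otimes k$.

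The orders $\mathcal O_w$, including $\mathcal O_v$, and the Hilbert--Schmidt norms define a hermitian bundle $\cE$ in $A_x$.

\begin{lemma}\label{l:slopes}
Let $x\in Y_0$.
\begin{enumerate}
\item Both $\hat\mu_{\max}(\cE)$ and $\hat\mu_{\max}(\cE)-\hat\mu_{\min}(\cE)$ are at most $Ch$.
\item If $y\in A_x$ is small and $\rk y=s\ge1$, then $y_v\notin\cN(s/2,e^{-Ch})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $A_x$ is simple and spanned by $S_x$. So for some $z,z'\in S_x$, the map $y\mapsto zyz'$ induces a nonzero map from the first piece of the Harder--Narasimhan filtration to its last quotient. This map has height at most $Ch$, whence $\hat\mu_{\max}\le\hat\mu_{\min}+Ch$. The trace form gives a map $\cE\to\cE^\vee$ of height at most $0$, whence $\hat\mu_{\min}\le0$. This proves (1).

Let $\phi$ be left multiplication by $y$, and let $\rho$ be its rank over $k$. Comparing the degrees of $\cE/\ker\phi$ and of the saturated image gives
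\[
\operatorname{ht}(\wedge^\rho\phi)\ge-\rho(\hat\mu_{\max}-\hat\mu_{\min})\ge-C\rho h.
\]
If $y_v\in\cN(s/2,\eta)$ with $\eta\le1$, then $\phi_v\in\cN(\rho/2,\eta)$, because $\mathcal O_v$ is a sum of copies of $V_{\mo}$. Hence $\operatorname{ht}(\wedge^\rho\phi)\le C\rho h+\frac\rho2\log\eta$. This proves (2).
\end{proof}

\subsection{The upper bound}

The reverse Minkowski theorem of \cite{RS} involves the logarithm of the dimension, which would cost us a power of $\log d$. We use the following variant. Its proof is that of \cite{RS}, with Pisier's regular position in place of the $\ell\ell^*$-estimate. See \cite{LRR} for a recent approach to such inequalities.

\begin{lemma}\label{l:RM}
Let $\LL\subset\RR^p$ be a lattice all of whose sublattices have covolume at least $1$. For $t\ge C$ we have $\theta_t(\LL):=\sum_{y\in\LL}e^{-\pi t^2|y|^2}\le e^{Cp/t}$.
\end{lemma}

\begin{proof}
Let $\gamma_t$ be the probability measure with density $t^pe^{-\pi t^2|y|^2}$. Let $\mathcal V$ be the Voronoi cell, and put $f(\LL)=\gamma_t(\mathcal V)$. A lattice as in the statement is called stable if it has covolume $1$. The following facts are proved in \cite[\S\S2--4]{RS}.
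\begin{enumerate}
\item $\theta_t(\LL)f(\LL)\le1$.
\item $f(\LL)\ge f(\LL')f(\LL/\LL')$ for every primitive sublattice $\LL'$.
\item The stable lattices form a compact set. A lattice on its boundary has a proper nonzero primitive sublattice $\LL'$ with $\LL'$ and $\LL/\LL'$ stable.
\item If $\LL$ is a local minimum of $f$ among lattices of covolume $1$, then $\gamma_t(\mathcal V)\ge\gamma_t(g\mathcal V)$ for all $g\in\SL_p(\RR)$.
\end{enumerate}
By (1) it suffices to show that $f(\LL)\ge e^{-Cp/t}$. The quotients of the canonical filtration of $\LL$ are dilates of stable lattices by factors at least $1$. By (2), (3) and induction on $p$, we may therefore assume that $\LL$ is as in (4).

Let $B$ be the Euclidean ball of volume $1$. By Pisier's theorem \cite[Theorem 7.13 and Corollary 7.16]{Pi}, there is $g\in\SL_p(\RR)$ such that, for every $s\ge1$, the ball $B$ is covered by $\exp(Cps^{-3/2})$ translates of $sg\mathcal V$. Translating a symmetric convex body does not increase its Gaussian measure. Taking $s=t^{2/3}$, and using the fourth moment of $\gamma_t$, we get
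\[
\gamma_t(g\mathcal V)\ge e^{-Cp/t}\gamma_t(t^{-2/3}B)\ge e^{-Cp/t}(1-Ct^{-4/3}).\qedhere
\]
\end{proof}

\begin{proposition}\label{p:upper}
Let $x\in Y_0$ and $j,s\ge1$. The number of $j$-small $y\in A_x$ with $\rk y\le s$ is at most $\exp\big(Cds\,n^{11/12}e^{Cjh/d}\big)$.
\end{proposition}

\begin{proof}
Modify $\cE$ by allowing $\|y\|_v\le e^{jh}$ and by dividing the norm at each embedding $\iota$ by $T_\iota^j$. The new bundle $\cE'$ has $\hat\mu_{\max}\le Cjh$. Let $\LL$ be the underlying $\ZZ$-lattice, with $|y|^2=\sum_\iota|y|_\iota^2$. It has rank at most $2dn^2$. The elements to be counted lie in $\LL$ and satisfy $|y|^2\le ds$. So for every $t$ their number is at most $e^{\pi t^2ds}\theta_t(\LL)$.

Suppose that $s\ge n^{3/4}$. Let $W\subset\LL$ be the first piece of the Harder--Narasimhan filtration over $\ZZ$. Then $W\otimes\mo_k$ is semistable of slope $d\hat\mu(W)$, and the natural map $W\otimes\mo_k\to\cE'$ has height at most $0$. So $\hat\mu_{\max}(\LL)\le Cjh/d$, and Lemma \ref{l:RM} applies to $e^{Cjh/d}\LL$. With $t=n^{1/3}e^{Cjh/d}$, the logarithm of the count is
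\[
\ll ds\,n^{2/3}e^{2Cjh/d}+dn^{5/3}.
\]
This is enough, because $n^{5/3}\le sn^{11/12}$.

Suppose that $s<n^{3/4}$. We may assume that some $y_0\ne0$ is counted. Choose a $k$-basis $e_1,e_2,\dots$ of $A_x$ among the elements $zy_0z'$ with $z,z'\in S_x$. Filter $\cE'$ by the subbundles on which $\tr(ye_1)=\dots=\tr(ye_i)=0$. The form $y\mapsto\tr(ye_i)$ has height at most $\frac d2\log s+Cjh$, and this bounds the degree of the $i$-th quotient line bundle.

By the inequality of arithmetic and geometric means, nonzero vectors of each quotient have length at least $\delta=\sqrt{d/s}\,e^{-Cjh/d}$. A packing argument shows that a quotient has at most $(2a+1)^d$ vectors of length at most $a\delta$. Choose $t$ with $\pi t^2\delta^2=3d\log n$. Each quotient then has
\[
\theta_t\le1+\sum_{a\ge1}(2a+3)^dn^{-3da^2}\le1+n^{-2}.
\]
By Poisson summation $\theta_t$ is submultiplicative along filtrations, so $\theta_t(\LL)\le e^2$. The logarithm of the count is therefore $\ll ds^2e^{2Cjh/d}\log n$, which is again enough.
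\end{proof}

\subsection{Nondegenerate blocks}

The decomposition of $V$ under $\SL_m$ cuts an endomorphism into at most $64$ blocks of size $m\times m$, and at most $16$ further rows and columns. Up to the automorphism $g\mapsto{}^tg^{-1}$, the group $\SL_m$ acts on a block by $P\mapsto gP\,{}^tg$ (first type) or by $P\mapsto gPg^{-1}$ (second type).

A \emph{position} of size $\sigma$ consists of a block and of sets $I,J$ of $\sigma$ rows and $\sigma$ columns, with $I\cap J=\emptyset$ in the second type. We say that $y$ is \emph{$\eta$-nondegenerate} in this position if the block $P$ of $y_v$ satisfies $\|P_{IJ}^{-1}\|\le\eta^{-1}$.

\begin{lemma}\label{l:nondeg}
Let $x\in Y_0$. There are a small $y\in A_x$, an element $g\in\SL_m(\mo_v)$ and a position of size $1\le\sigma\le m/4$ such that $\rk y\ll\sigma$ and $gyg^{-1}$ is $e^{-Ch}$-nondegenerate in this position.
\end{lemma}

\begin{proof}
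Let $\mathcal Z$ be the algebra of endomorphisms of $V$ which commute with $\SL_m$ and kill the trivial summand. Their blocks are scalar. So $\mathcal Z$ embeds in $M_8(k_v)$, and an element of $\mathcal Z\cap\cN(m-1,\eta)$ has norm at most $\eta$. We first find a small $y$ and $1\le\sigma\le m/4$ with
\begin{equation}\label{e:far}
\rk y\ll\sigma,\qquad y_v\notin\mathcal Z+\cN(400\sigma,\eta),\qquad\eta=e^{-Ch}.
\end{equation}

By the Amitsur--Levitzki theorem, the standard polynomial $s_{16}$ vanishes on $\mathcal Z$ but not on $A_x$. Since it is multilinear, $p=s_{16}(z_1,\dots,z_{16})\ne0$ for some $z_i\in S_x$. The elements $zpz'$ with $z,z'\in S_x$ span $A_x$. Polarising a minor of size $800$, we find a sum $y_0$ of at most $800$ of them with $s:=\rk y_0\ge800$.

If $s\le m/2$, take $y=y_0$ and $\sigma=\lfloor s/800\rfloor$. Suppose that $y_v\in b+\cN(s/2,\eta)$ with $b\in\mathcal Z$. Then $b\in\cN(3s/2,\eta)$, so $\|b\|\le\eta$ and $y_v\in\cN(s/2,\eta)$. This contradicts Lemma \ref{l:slopes}.

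If $s>m/2$, then $\rk p>m/1600$. Take $\sigma=\lfloor cm\rfloor$. If every $z_i$ lay in $\mathcal Z+\cN(400\sigma,\eta)$ at $v$, then expanding $s_{16}$ would give $p_v\in\cN(C\sigma,e^{Ch}\eta)$. For $c$ and $\eta$ small enough this contradicts Lemma \ref{l:slopes}. So we can take for $y$ one of the $z_i$. This proves \eqref{e:far}.

As $64\cdot5\sigma+32\le400\sigma$, some block $P$ of $y_v$ is of the first type and not in $\cN(5\sigma,\eta)$, or of the second type and not in $k_v+\cN(5\sigma,\eta)$. Maximise $|\det P_{IJ}|\,\eta^{-|I|}$ over the $\SL_m(\mo_v)$-orbit of $P$ and over positions of size at most $\sigma$ in this block, including the empty one. If the maximum has $|I|=\sigma$, Cramer's rule gives $\|P_{IJ}^{-1}\|\le\eta^{-1}$ and we are done.

Otherwise let $R$ be the complement of $I\cup J$, and let $Z=P_{RR}-P_{RJ}P_{IJ}^{-1}P_{IR}$. Maximality gives $|Z_{ab}|\le\eta$, for all $a,b$ in the first type and for $a\ne b$ in the second. In the second type this also holds for the conjugates of $Z$ by elementary matrices, so $|Z_{aa}-Z_{bb}|\le\eta$. Restoring at most $2\sigma$ rows and $2\sigma$ columns, we find that $P$ lies in $\cN(5\sigma,\eta)$, respectively in $k_v+\cN(5\sigma,\eta)$. This is a contradiction.
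\end{proof}

\subsection{Proof of \eqref{e:rank}}

Fix a position of size $\sigma$. Call $y$ \emph{admissible} if it is small, has rank $\ll\sigma$ and is $\eta$-nondegenerate in this position, with the constants and the value $\eta=e^{-Ch}$ of Lemma \ref{l:nondeg}. Let $E$ be the set of $x\in Y_0\SL_m(\mo_v)$ such that $A_x$ contains an admissible element.

Choose $i$ with $q_v^i\le e^{Ch}$ such that $q_v^{-i}\|y\|_v<\eta$ for all admissible $y$. Admissibility is preserved by the subgroup of $\SL_m(\mo_v)$ which fixes, modulo $\varpi^i$, the $2\sigma$ basis vectors or covectors defining $P_{IJ}$. This subgroup has index at most $q_v^{2m\sigma i}$. There are at most $64\cdot4^m$ positions. So by Lemma \ref{l:nondeg} and Fubini's theorem we can choose the position, with $1\le\sigma\le m/4$, so that
\[
\mu(E)\ge e^{-Cm\sigma h}.
\]

Let $R$ be the complement of $I\cup J$, so that $|R|\ge m/2$. For $l\ge1$ let $\mathcal U\subset\SL_m(k_v)$ be the compact group of matrices $1+Z$, where $Z$ is supported on $R\times I$ and $\|Z\|\le q_v^l$. In both types, $1+Z$ fixes $P_{IJ}$ and sends $P_{RJ}$ to $P_{RJ}+ZP_{IJ}$. If $y$ and its conjugate by $1+Z$ are both admissible, then $\|Z\|\le e^{Ch}$. Hence, when $q_v^l\ge e^{Ch}$, for any given $y$ the proportion of $u\in\mathcal U$ with $uyu^{-1}$ admissible is at most $(e^{Ch}q_v^{-l})^{m\sigma/2}$.

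There is $x\in E$ such that $xu^{-1}\in E$ for a proportion at least $\mu(E)$ of $u\in\mathcal U$. For each such $u$ there is $y\in A_x$ with $uyu^{-1}$ admissible. Choose $l$ with $l\lambda_v\ll h$ so large that the two bounds force at least $e^{m\sigma h}$ distinct elements $y$. All of them are small and have rank $\ll\sigma$.

Proposition \ref{p:upper} holds at $x$, because conjugation by $\SL_m(\mo_v)$ preserves smallness and rank. Therefore
\[
m\sigma h\ll d\sigma n^{11/12}e^{Ch/d}.
\]
Since $m\gg n$ and $h\ge d$, we get $e^{Ch/d}\gg n^{1/12}$. This proves \eqref{e:rank}. \qed

\section{Estimates for the parahoric factors and the discriminant}\label{s:disc}

From now on we use \eqref{e:rank} in the form $(2N)^d\le e^{Ch}$. For $x\in Y_0$ choose $F_1(x),\dots,F_{N^2}(x)\in\Ad S_x$ linearly independent over $k$, and put
\[
\delta(x)=\det\big(\tr F_i(x)F_j(x)\big)\in k^\times.
\]
This number is integral outside $\Sigma$. Hadamard's inequality gives $|\iota\delta|\le(NT_\iota)^{2N^2}$, and \eqref{e:advnorm} gives $|\delta|_v\le e^{2hN^2}$. By the product formula,
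\begin{equation}\label{e:gram}
\sum_{w\notin\Sigma}\ord_w(\delta)\log q_w\ll N^2h,\qquad|\iota\delta|\ge e^{-CN^2h}\ \text{ for every }\iota.
\end{equation}

\subsection{Proof of \eqref{e:para}}

Let $w\notin\Sigma$. Suppose that $\fL_w\otimes\overline{\FF}_w$ has a $K_w$-invariant filtration with quotients of dimensions $a_i$. Modulo $\varpi$ the Gram matrix then has rank at most $\sum a_i^2$, so $\ord_w\delta\ge N^2-\sum a_i^2$.

If $w$ is not a division place, the special fibre has a quotient of dimension $n_w$ by a smooth normal subgroup. We can take $a_1=u_w$ and $a_2=n_w$, which gives $\ord_w\delta\ge2n_wu_w\gg Nu_w$ by \eqref{e:uw}.

If $K_w=\SL_m(\mo_D)$, where $D$ has index $e\ge2$, then the radical filtration of $M_m(\mo_D)/\varpi$ has quotients of dimension $(N+1)/e\le2N/3$. By the Brauer--Nesbitt theorem the composition factors of $\fL_w\otimes\overline{\FF}_w$ satisfy the same bound. So $\ord_w\delta\ge N^2/3$.

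Now \eqref{e:para} follows from \eqref{e:gram} and from $u_v\lambda_v\le Nh$. \qed

\subsection{Proof of \eqref{e:disc}}

We first show that the traces $\tr F_i(x)F_j(x')$ really vary at every archimedean place.

Let $w\mid\infty$ be defined by $\iota$. Choose a maximally compact Cartan subalgebra of $\g\otimes k_w$ and, if $w$ is real, a system of positive roots stable under the Cartan involution. Let $Z$ be $\sqrt{-1}$ times the half-sum of the positive coroots. It lies in the Lie algebra of the maximal compact subgroup. On $\g\otimes_\iota\CC$, the operator $\ad Z$ is skew-hermitian of norm at most $N$. Its eigenvalues lie in $\sqrt{-1}\,\ZZ$ and have multiplicities at most $r\le N/3$.

\begin{lemma}\label{l:vary}
For $x,x'\in Y_0$ there are $i,j$ with $\big|\tr\big([\ad Z,F_i(x)_\iota]F_j(x')_\iota\big)\big|\ge e^{-Ch}$.
\end{lemma}

\begin{proof}
The $F_i(x)_\iota$ define a map $\CC^{N^2}\to\End(\g\otimes_\iota\CC)$ of norm at most $e^{Ch}$, whose determinant has modulus $|\iota\delta(x)|^{1/2}$. By \eqref{e:gram}, all but $N^2/10$ of its singular values are at least $e^{-Ch}$. The same holds for $x'$. All but $N^2/3$ of the singular values of $F\mapsto[\ad Z,F]$ are at least $1$. Since $\frac1{10}+\frac1{10}+\frac13<1$, the matrix of traces in the statement has norm at least $e^{-Ch}$.
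\end{proof}

Let $B$ be a large absolute constant; the constants $C$ below do not depend on it. Put $\xi=e^{-Bh}$. By Lemma \ref{l:gap} there is $\nu$ supported on $|g|_v\le CBh$ with $\|\nu\|\le\xi$.

Let $\mathfrak p$ be the prime ideal of $v$. For $g\in\supp\nu$, $\gamma\in S_x$ and $\gamma'\in S_{xg}$ we have $\gamma g\gamma'g^{-1}\in\G_x$. So by \eqref{e:advnorm},
\begin{equation}\label{e:integral}
\tr\Ad(\gamma g\gamma'g^{-1})\in\mathfrak p^{-l}
\end{equation}
for a fixed $l$ with $l\lambda_v\le CBh$. This uses only the conditions on $\gamma,\gamma'$ at the finite places. We shall prove that
\[
\Delta_k^{1/2}\le q_v^l\prod_\iota NT_\iota^2,
\]
which gives \eqref{e:disc}.

Suppose not, and let $\mathfrak d$ be the different of $k$. By Minkowski's theorem there is $b\ne0$ in $\mathfrak p^l\mathfrak d^{-1}$ with $|\iota b|\le(NT_\iota^2)^{-1}$ for all $\iota$. After multiplying $b$ by an integer, we may assume that $|\iota b|\ge(2NT_\iota^2)^{-1}$ for some $\iota$. Let $w$ be the corresponding place. Define the real bilinear form
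\[
\beta(F,F')=\sum_\iota\iota(b)\tr(F_\iota F'_\iota).
\]
Put $t=\xi^{1/4}$. Let $u\in\G(k_w)$ be one of $1$, $\exp(tZ)$ and, if $w$ is complex, $\exp(\sqrt{-1}\,tZ)$. On $Y_0u^{-1}$ define $F_i^u(x)=\Ad(u)F_i(xu)\Ad(u)^{-1}\in\Ad\G_x$.

Conjugation by $g\in\G(k_v)$ does not change archimedean components. So \eqref{e:integral} shows that $\beta(F_i^u(x),F_j(xg))$ is the trace of an element of $\mathfrak d^{-1}$. Thus
\begin{equation}\label{e:integer}
\beta(F_i^u(x),F_j(xg))\in\ZZ\qquad(x\in Y_0u^{-1},\ g\in\supp\nu,\ xg\in Y_0).
\end{equation}

By the choice of $b$, we can write $\beta(F^u_i(x),F_j(x'))=\langle f(x),f'(x')\rangle$, where $f,f'$ take values of norm $\ll\sqrt d$ in a Euclidean space. Expand $1-\cos2\pi\langle f,f'\rangle$ as a power series, and apply the spectral gap to the tensor powers of $f$ and $f'$, extended by zero. The integrals of this function over pairs $(x,xg)$ and over independent pairs $(x,x')$ then differ by at most $\xi e^{Cd}$. By \eqref{e:integer} the first integral vanishes. After a change of variable,
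\[
\iint_{Y_0\times Y_0}\Big(1-\cos2\pi\beta\big(\Ad(u)F_i(x)\Ad(u)^{-1},F_j(x')\big)\Big)d\mu(x)\,d\mu(x')\le\xi e^{Cd}.
\]

Sum over $i$, $j$ and $u$. We find $x,x'\in Y_0$ at which all these values of $\beta$ are within $\xi^{1/2}e^{Ch}$ of an integer. The values at $u$ and at $1$ differ by at most $te^{Ch}$, which is less than $1/2$ for large $B$. So they differ by at most $2\xi^{1/2}e^{Ch}$. Taylor's formula in $t$, whose error term is at most $t^2e^{Ch}$, and the lower bound on $b$ at $w$ now give
\[
\big|\tr\big([\ad Z,F_i(x)_\iota]F_j(x')_\iota\big)\big|\le\xi^{1/4}e^{Ch}\qquad\text{for all }i,j,
\]
where $\iota$ defines $w$. For large $B$ this contradicts Lemma \ref{l:vary}. \qed

\section{Estimate for the level}\label{s:level}

We prove \eqref{e:level}. For $\gamma\in\G_x$ let $\rho(\gamma)$ be the rank of $\Ad\gamma-1$. We find one element with many conjugates in $U^v$, and deduce that $U^v$ is large. Haar measures on compact groups have mass one.

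\subsection{Counting elements of small height}

Let $\mathcal B'$ be obtained from $\mathcal B$ by replacing each $h_w$ by $4h_w$ and $U^v$ by $K^v$.

\begin{lemma}\label{l:count}
For $x\in Y_0$ and $\rho\ge1$ there are at most $e^{C\rho h}$ elements $\gamma\in\G_x\cap\mathcal B'$ with $\rho(\gamma)=\rho$.
\end{lemma}

\begin{proof}
We work in $A_x$ in large rank, and in the adjoint representation in bounded rank. Choose a basis $(z_i)$ of the algebra from $S_x$. The linear coordinates $\tr(\gamma z_i)$ are integral outside $\Sigma$, at most $e^{Ch}$ at $v$, and at most $NT_\iota^C$ at $\iota$. By the product formula and a packing argument, they lie in a subset of $k$ with at most $e^{Ch}$ elements. This settles the case of bounded rank.

In large rank let $s\ge1$ be the least rank of $\gamma-\lambda$, $\lambda\in\bar k$, in the standard representation. We claim that $ns\ll\rho$. If $s\le n/10$, the centraliser of $\gamma$ in $\g$ preserves the image of $\gamma-\lambda$, so $\rho\ge s(n-s)-s(s+1)/2$. If $s>n/10$, note that the standard module is generated over $\bar k[\gamma]$ by $n-s$ vectors. The elements of $\g$ which kill them form a space of dimension at least $s(s-1)/2$, which meets the centraliser trivially. The claim follows.

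Thus the elements to be counted are scalar plus rank $\ll\rho/n$ in each factor of $A\otimes\bar k$. They lie in the closure of the image of a quadratic map in $C\rho$ variables. This variety has dimension at most $C\rho$ and degree at most $2^{C\rho}$. An irreducible variety $\mathcal X$ has at most $\deg\mathcal X\cdot H^{\dim\mathcal X}$ points in a grid of side $H$, as one sees by slicing with coordinate hyperplanes. The lemma follows.
\end{proof}

By Fubini's theorem there is $x\in Y_0$ such that $xb\in Y_0$ for at least half of the $b\in K^v$. For each such $b$, two elements of $S_{xb}$ have a noncentral commutator. It has the form $b^{-1}\gamma b$ with $\gamma\in\G_x\cap\mathcal B'$.

Apply Lemma \ref{l:count} and sum over $\rho$ with weights $2^{-\rho}$. We obtain a single $\gamma\in\G_x\cap\mathcal B'$, with $\rho=\rho(\gamma)\ge1$, whose component in $K^v$ is a commutator of that group, and such that
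\begin{equation}\label{e:many}
\Omega=\{b\in K^v:xb\in Y_0,\ b^{-1}\gamma b\in U^v\}\quad\text{has measure at least }e^{-C\rho h}.
\end{equation}

\subsection{Reduction to local statements}

\begin{lemma}\label{l:tree}
Let $K^v=H_0\supset H_1\supset\dots\supset H_l$ be open subgroups. For $b\in K^v$ let $p_i(b)$ be the proportion of the cosets of $H_{i+1}$ in $bH_i$ which meet $\Omega$. There is $b\in\Omega$ with $\prod_ip_i(b)\ge\vol\Omega$.
\end{lemma}

\begin{proof}
At each step pass to the coset in which $\Omega$ has the largest density. This multiplies the density by at least $1/p_i$, and the final density is at most $1$.
\end{proof}

Choose places $w_1,\dots,w_e\ne v$ and $f\ge1$ such that $U^v$ contains all the $K_{w_i}(f)$ and the product of the remaining $K_w$. Form a chain by shrinking $K_{w_1}$ through $K_{w_1}(1),\dots,K_{w_1}(f)$, then $K_{w_2}$, and so on. For $w=w_i$, let $U_w$ be the projection to $K_w$ of the intersection of $U^v$ with the last term of the chain which contains $K_w$. Then $U_w$ is normalised by $U^v$, and $[K^v:U^v]=\prod_w[K_w:U_w]$.

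Take $b$ from Lemma \ref{l:tree}, and replace $x$ by $xb$ and $\gamma$ by $b^{-1}\gamma b$. Now $x\in Y_0$, and the component of $\gamma$ in $K^v$ lies in $U^v$. Put
\[
\Omega_w=\{z\in K_w:z^{-1}\gamma z\gamma^{-1}\in U_w\}.
\]
For $j\ge0$ let $p_{w,j}$ be the proportion of the cosets of $K_w(j+1)$ in $K_w(j)$ which meet $\Omega_w$, where $K_w(0)=K_w$. It equals $1$ for $j\ge f$. By \eqref{e:many},
\begin{equation}\label{e:pwj}
\prod_{w,j}p_{w,j}\ge e^{-C\rho h}.
\end{equation}

Let $t=\lceil N/\rho\rceil$, and consider
\[
\theta=\sum_{i=1}^ta_i(\Ad\gamma-1)a_i'.
\]
Since $t\rho\ge N$, the determinant of $\theta$ is a nonzero polynomial of degree $2N$ in the endomorphisms $a_i,a_i'$. Since $\Ad S_x$ spans, polarisation shows that $\det\theta\ne0$ for some $a_i,a'_i$ which are sums of at most $2N$ elements of $\Ad S_x$. Fix these, and put $\kappa_w=\ord_w\det\theta$. The product formula gives
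\begin{equation}\label{e:kappa}
\sum_{w\notin\Sigma}\kappa_w\log q_w\ll Nh.
\end{equation}

In the next two lemmas we fix $w=w_i$, and write $q,\kappa,p_j,\fL,K(j)$ for $q_w,\kappa_w,p_{w,j},\fL_w,K_w(j)$.

\subsection{Positive depth}

\begin{lemma}\label{l:deep}
We have $[K(1):U_w\cap K(1)]\le q^{3\kappa}\prod_{j\ge1}p_j^{-t}$.
\end{lemma}

\begin{proof}
Smoothness gives compatible $K_w$-equivariant isomorphisms
\[
K(j)/K(j')\cong\varpi^j\fL/\varpi^{j'}\fL\qquad(1\le j\le j'\le2j).
\]
Let $\fL'=\sum_ia_i(\Ad\gamma-1)\fL$. It contains $\theta\fL$, so its elementary divisors $\varpi^{b_1},\dots,\varpi^{b_N}$ in $\fL$ satisfy $\sum b_i\le\kappa$.

Let $P_j\subset K(j)$ be the preimage of $\varpi^j\fL'+\varpi^{2j}\fL$. Then $P_{j+1}\subset P_j$, and $P'_j=P_{j+1}K(2j)$ is the preimage of $\varpi^{j+1}\fL'+\varpi^{2j}\fL$. Computing in $K(1)/K(2)$ and in $K(j+1)/K(2j+2)$, we find
\begin{equation}\label{e:loss}
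[K(1):P_1]\le q^\kappa,\qquad[P_j':P_{j+1}]\le q^{2\#\{i\,:\,b_i\ge j\}}.
\end{equation}

The map $(Z_1,\dots,Z_t)\mapsto\sum a_i(\Ad\gamma-1)Z_i$ induces a surjective homomorphism
\[
(K(j)/K(j+1))^t\to P_j/P'_j.
\]
The image of $U_w\cap K(j)$ in $\varpi^j\fL/\varpi^{2j}\fL$ is a module over $\ZZ[\Ad S_x]$. It contains $(\Ad\gamma-1)Z$ whenever $Z$ represents an element of $\Omega_w\cap K(j)$. So our homomorphism maps a set of density $p_j^t$ into the image of $U_w\cap P_j$. This image therefore has index at most $p_j^{-t}$, and
\[
[P_j:U_w\cap P_j]\le p_j^{-t}\,[P'_j:P_{j+1}]\,[P_{j+1}:U_w\cap P_{j+1}].
\]
Multiply over $j\ge1$ and use \eqref{e:loss}.
\end{proof}

\subsection{Depth zero}

We use the following results on a finite quasisimple group $Q$ of Lie type over $\FF_q$. By \cite[Theorem A]{LT}, every irreducible character $\chi$ satisfies
\begin{equation}\label{e:LT}
|\chi(g)|\le\chi(1)^{1-c\log|g^Q|/\log|Q|}.
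\end{equation}
By \cite[\S6]{LT}, if $Q$ is classical of large degree $n$ and the largest eigenspace of $g$ has codimension $s$, then $\log|g^Q|\gg ns\log q$. By \cite[Theorem 1.1]{LS}, we have $\sum_\chi\chi(1)^{-2}\le\sqrt2$ once $|Q|\ge C$.

\begin{lemma}\label{l:zero}
If $q^N\ge C$, then $[K_w:U_wK(1)]\le q^{8(\kappa+u_w)}p_0^{-Ct}$.
\end{lemma}

\begin{proof}
The index is at most $q^{2N}$, so we may assume that $\kappa+u_w<N/4$. The largest simple factor of $\mathsf M_w$ is then unique, hence defined over $\FF_q$. The special fibre therefore has an absolutely almost simple quotient $\mathsf Q$ with smooth connected kernel of dimension $u_w$. The quotient map is surjective on Lie algebras and, by Lang's theorem, on $\FF_q$-points.

The derived group $Q$ of $\mathsf Q(\FF_q)$ is quasisimple and has index at most $q^2$. The index is $1$ if $u_w=0$, because $\mathsf Q$ is then simply connected. Let $H$ be the intersection of $Q$ with the image of $U_w$. Then
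\[
[K_w:U_wK(1)]\le q^{4u_w}[Q:H].
\]

The image $g$ of $\gamma$ is a commutator, so it lies in $Q$. Let $\rho'$ be the rank of $\Ad g-1$ on the Lie algebra of $\mathsf Q$. On this quotient of $\fL/\varpi\fL$ the operator $\theta$ has corank at most $\kappa$. So $t\rho'\ge N-u_w-\kappa\ge3N/4$.

We claim that $\log|g^Q|\gg\rho'\log q$. In large rank, $\rho'$ is at most the dimension of the class of $g$ in $\mathsf Q$, which is at most $2ns$, and we use the bound quoted above. In bounded rank, $g$ is not central and proper subgroups of $Q$ have index at least $q^c$. This proves the claim. By \eqref{e:LT}, every $\mathsf Q(\FF_q)$-conjugate $g'$ of $g$ satisfies $|\chi(g')|\le\chi(1)^{1-a}$, where $a=c/t\le1$.

For one such $g'$, a proportion at least $p_0$ of the $z\in Q$ satisfy $z^{-1}g'z\in Hg$. Let $m_\chi\le\chi(1)$ be the dimension of the $H$-invariants in $\chi$. The average of $\chi$ over $Hg$ has modulus at most $m_\chi$, and the numbers $\pi_\chi=m_\chi\chi(1)/[Q:H]$ sum to $1$. The orthogonality relations and Jensen's inequality give
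\[
p_0\le\sum_\chi\frac{m_\chi|\chi(g')|}{[Q:H]}\le\sum_\chi\pi_\chi\chi(1)^{-a}\le\Big(\sum_\chi\pi_\chi\chi(1)^{-4}\Big)^{a/4}\le\Big(\frac{\sqrt2}{[Q:H]}\Big)^{a/4}.
\]
If $H\ne Q$, the last term is at most $[Q:H]^{-a/8}$. In all cases $[Q:H]\le p_0^{-8/a}$.
\end{proof}

\subsection{Proof of \eqref{e:level}}

There are $\ll d$ places with $q_w^N<C$, and at each of them $[K_w:K_w(1)]\ll1$. So Lemmas \ref{l:deep} and \ref{l:zero} give
\[
\log[K^v:U^v]\ll d+\sum_{w\notin\Sigma}(\kappa_w+u_w)\log q_w+t\sum_{w,j}\log p_{w,j}^{-1}.
\]
By \eqref{e:kappa}, \eqref{e:para}, \eqref{e:pwj} and $t\rho\le2N$, the right-hand side is $\ll Nh$. This completes the proof of Theorem \ref{t:estimates}. \qed

\section{Optimality}\label{s:sharp}

\subsection{Proof of Theorem \ref{t:sharp}(1)}

Here implied constants may depend on $G$. The group $G$ is classical. Let $\G$ be its standard simply connected form over $\QQ$, or over $\QQ(\sqrt{-1})$ if $G$ is complex, and let $\Gamma_1$ be the image in $G$ of its integral points. As $G$ is noncompact, $\Gamma_1$ contains a unipotent element $u\ne1$ such that $u-1$ has rank at most $2$ in the standard complex representation. One can take a transvection, possibly quaternionic, or an Eichler transformation.

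Let $\mathfrak p$ be a prime of degree one and large norm $p$ at which $\G$ splits. By strong approximation, reduction modulo $\mathfrak p$ is surjective. Fix a small ball $B$ in the regular part of $\Gamma_1\bs X$.

The principal congruence subgroup $\Gamma(\mathfrak p)$ has covolume comparable to $p^N$. It is normal in $\Gamma_1$ and contains $u^p$, and $\|\Ad u^p\|\ll p^4$. So every point above $B$ lies in the $(2\log p+O(1))$-thin part. These points form a fixed proportion of the volume. Hence \eqref{e:conj} forces $\beta\le2/N\le2/r^2$.

Let $\Gamma_0(\mathfrak p)$ be the stabiliser of a line modulo $\mathfrak p$ in the standard representation, isotropic in the orthogonal case. Its covolume is $\gg p^r$. The element $u$ fixes all lines in a subspace of codimension $2$, hence a proportion $\gg p^{-2}$ of the cosets of $\Gamma_0(\mathfrak p)$. The corresponding lifts of $B$ lie in the $R$-thin part for a fixed $R$. So $\vol(M_{\le R})\gg(\vol M)^{1-2/r}$, and \eqref{e:conj} forces $\alpha\le2/r$. \qed

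\subsection{Proof of Theorem \ref{t:sharp}(2)}

The restricted root system is the absolute one, with all multiplicities equal to some $e\in\{1,2\}$. In polar coordinates the volume densities of $X$ and of its compact dual are $\prod_{a>0}\sinh^ea$ and $\prod_{a>0}\sin^ea$, with the same constant factor. The compact dual has volume one and is covered by the alcove $\mathcal P=\{0\le a\le\pi\text{ for all }a>0\}$. So the constant factor is at least $1/\vol\mathcal P$.

Let $R\ge1$. Let $Z$ be the multiple of the sum of the positive coroots on which the highest root takes the value $R$. Then $a(Z)\gg1/r$ for all $a>0$, and $\sum_{a>0}a(Z)\gg r^2R$. Integrating over $Z+\mathcal P$, we see that the ball of radius $R+\pi$ in $X$ has volume at least
\[
\prod_{a>0}\sinh^ea(Z)\ge\exp\big(cr^2R-Cr^2\log r\big).
\]
For $R\ge CL(M)$ this exceeds $\vol M$, so no such ball embeds in $M$. \qed

\end{document}
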